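\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\U{\mathbb U}
\newcommand\T{\mathbb T}
\newcommand\PP{\mathbb P}
\newcommand\FS{\omega_{FS}}
\newcommand\eps{\varepsilon}
\newcommand\lc{\operatorname{cap}}
\newcommand\supp{\operatorname{supp}}
\newcommand\step[1]{\medskip\noindent${\bf #1^0.}$ }
\numberwithin{equation}{section}
\title{Symplectically rigid sets are non-pluripolar}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract:} We show that symplectic rigidity, without any smoothness, forces a set to be large for pluripotential theory. Every $C^0$ Lagrangian submanifold of $\C^n$ is non-pluripolar. If it is H\"older, it is non-plurithin at each point, even after a pluripolar set is removed. The Ekeland--Hofer capacity of a compact set is at most $\pi$ times the square of its logarithmic capacity. This sharp form of P\'olya's inequality extends Gromov's non-squeezing theorem from the cylinder to all polynomial lemniscates. Compact pluripolar sets can be squeezed symplectically into arbitrarily thin cylinders. In a compact K\"ahler manifold, all compact sets of small capacity are stably displaceable, which extends McLean's theorem on analytic subvarieties.

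\section{Introduction}

A real submanifold $M\subset\C^n$ is \emph{generic} when its tangent spaces span $\C^n$ over $\C$. A set $E$ is \emph{plurithin} at $z^0$ when some plurisubharmonic (psh) function $u$ near $z^0$ satisfies $u(z^0)=0$ and $u<-1$ on $E\setminus\{z^0\}$ near $z^0$. Edigarian and Wiegerinck [EW10] proved that a generic $C^1$ submanifold $M$, with a pluripolar set removed, is plurithin at no point of $M$. For $M$ of class $C^2$, Sadullaev and Zeriahi [SZ13] removed any set of measure zero. These results, like those of [Sa76], [C92] and [SZ16], rest on Bishop's equation and use the derivatives of $M$.

In one variable no derivatives are needed. A non-degenerate continuum is non-thin at its points, and P\'olya's inequality bounds area by logarithmic capacity. In several variables being a topological $n$-manifold is not enough, as a complex line in $\C^2$ shows. We show that symplectic rigidity can take the place of connectedness.

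Let $\omega_0=\sum dx_j\wedge dy_j$. A symplectic form $\Omega$ on an open subset of $\C^n$ is \emph{$\Lambda$-tame} if
$$
|\Omega(\xi,\eta)|\le\Lambda|\xi||\eta|,\qquad \Omega(\xi,i\xi)\ge|\xi|^2/\Lambda .
$$

\noindent{\bf Definition.} {\it A tame chart at $z^0$ is a continuous injection $h:\bar B\to\C^n$ of a closed ball centred at $0\in\C^n$, with $h(0)=z^0$, which is a uniform limit of smooth embeddings $h_k$ such that the forms $(h_k)_*\omega_0$ are $\Lambda$-tame for one $\Lambda$. A set $M$ is $C^0$-generic if at each of its points there is a tame chart with $h(\R^n\cap\bar B)\subset M$. It is H\"older generic if these charts can be chosen so that $h|_{\R^n\cap \bar B}$ and its inverse are H\"older continuous.}
\medskip

The $C^0$ Lagrangian and coisotropic submanifolds of [HLS15], for any K\"ahler form, are $C^0$-generic.
\medskip

\noindent{\bf Theorem 1.} {\it (a) No non-empty relatively open subset of a $C^0$-generic set is pluripolar.

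(b) If $M$ is H\"older generic and $P$ is pluripolar, then $M\setminus P$ is non-plurithin at every point of $M$.}
\medskip

For example, (b) applies to the graph $y=\varphi(x)$ of any H\"older map with $\|D\varphi-D\varphi^T\|\le\kappa<2$ in the sense of distributions. This includes the theorem of [EW10], as well as nowhere differentiable graphs. The bound $2$ is sharp, and the H\"older condition cannot be dropped (Section 3).

The next results concern arbitrary sets. For compact $K\subset\C^n$, let $V_K^*$ be the upper regularization of the supremum of all psh $u\le\log^+|z|+O(1)$ with $u|_K\le0$. The \emph{logarithmic capacity} is
$$
\lc K=\exp\Big(-\limsup_{z\to\infty}\,\big(V_K^*(z)-\log|z|\big)\Big).
$$
It vanishes exactly when $K$ is pluripolar. For open $D$, let $\lc D$ be the supremum over compact subsets. We write $c_{EH}$ and $c_{HZ}$ for the symplectic capacities of Ekeland--Hofer [EH89] and Hofer--Zehnder [HZ94].
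\medskip

\noindent{\bf Theorem 2.} {\it For every compact $K$ and every open $D$ in $\C^n$,
$$
c_{EH}(K)\le\pi(\lc K)^2,\qquad c_{HZ}(D)\le\pi(\lc D)^2 .
$$
If $D$ is a balanced pseudoconvex domain and $B(0,r)$ is the largest ball about $0$ in $D$, then $\lc D=r$, and both $c_{HZ}(D)$ and the Gromov width of $D$ equal $\pi r^2$.}
\medskip

\noindent{\bf Corollary.} {\it Let $Q$ be a polynomial of degree $d\ge1$ with top homogeneous part $Q_d$. If a ball of radius $r$ embeds symplectically in $\{|Q|<1\}$, then $r^d\max_{|z|=1}|Q_d(z)|\le1$.}
\medskip

The corollary is sharp for every homogeneous $Q$. The case $Q=z_1$ is Gromov's non-squeezing theorem [Gr85]. For $n=1$ and $D$ simply connected, Theorem 2 is P\'olya's inequality. The Gromov width of circular domains was known under convexity or toric symmetry assumptions; see [GHR22] and, in $\C^2$, [MRV26].

Small symplectic capacities do not by themselves produce embeddings. For sets of small logarithmic capacity we can construct them.
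\medskip

\noindent{\bf Theorem 3.} {\it Let $K\subset\bar B(0,1)$ be compact with $\lc K<e^{-A}$, $A>0$. Then a compactly supported Hamiltonian diffeomorphism of $\C^n$ maps $K$ into the cylinder $\{|z_1|^2<C_n/A\}$. In particular, a compact pluripolar set can be squeezed into an arbitrarily thin cylinder.}
\medskip

Finally let $(X,\omega)$ be a compact connected K\"ahler manifold. For compact $K\subset X$ put
$$
m_\omega(K)=\sup\{\max_X\varphi-\max_K\varphi:\ \varphi\in PSH(X,\omega)\}.
$$
Then $e^{-m_\omega(K)}$ is the Alexander--Taylor capacity, and $m_\omega(K)=\infty$ exactly when $K$ is locally pluripolar [GZ05]. The set $K$ is \emph{stably displaceable} if a compactly supported Hamiltonian diffeomorphism of $X\times T^*S^1$ moves $K\times S^1$ off itself. The \emph{Hofer norm} of a Hamiltonian diffeomorphism is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over the Hamiltonians generating it.
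\medskip

\noindent{\bf Theorem 4.} {\it (a) For every Hamiltonian diffeomorphism $\psi$ of $X$ and every $\delta>0$ there is $A$ with the following property. If $m_\omega(K)>A$, then some Hamiltonian diffeomorphism of Hofer norm less than $\delta$ coincides with $\psi$ near $K$.

(b) There is $A_0=A_0(X,\omega)$ such that every compact set with $m_\omega(K)>A_0$ is stably displaceable.}
\medskip

Usher [Us15, Theorem 2.15] proved that a proper analytic subvariety can be carried to any of its Hamiltonian images with arbitrarily small energy. McLean [Mc20, Corollary 6.21] proved that a compact one is stably displaceable. Their proofs use defining equations and stratifications, which pluripolar sets do not have.

Part (b) also gives a uniform Bernstein--Walsh inequality. Suppose that $\omega$ is the Chern form of a Hermitian line bundle $\mathcal L$. Taking $\varphi=k^{-1}\log|s|^2$, we get
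$$
\max_X|s|\le e^{kA_0/2}\max_K|s|,\qquad s\in H^0(X,\mathcal L^k),
$$
with the same constant for \emph{all} stably non-displaceable $K$. These include the heavy sets of [EP09].

We prove Theorem 1 with analytic annuli, obtained from Gromov's inhomogeneous Cauchy--Riemann equation in place of Bishop's equation. Theorem 2 comes from applying the submean inequality to the test loops of Ekeland and Hofer. For Theorems 3 and 4 we use psh functions to build taming forms that are not K\"ahler, and then apply Moser's method. An earlier link between Lagrangian geometry and complex analysis, through rational convexity, is due to Duval and Sibony [DS95].

Throughout, $dd^c=\frac i{2\pi}\partial\bar\partial$, $\U$ is the unit disc, and $\nu$ is normalized length on $\T=\partial\U$.

\section{Gromov's construction}

Let $\Omega$ be a $\Lambda$-tame form on $B(0,3R)$, and let $L\subset B(0,R)$ be a smooth closed connected $\Omega$-Lagrangian submanifold. Denote by $\mathcal F$ the set of $u\in W^{2,4}(\U,\C^n)$ such that $u|_\T$ is a contractible loop in $L$. We write $\bar\partial u=\partial u/\partial\bar\zeta$. We use two standard facts ([Gr85], [Al96], [MS12, Chapter 4 and Appendices B, C]).

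\begin{itemize}
\item[(G1)] $\mathcal F$ is a Banach manifold, and $\bar\partial:\mathcal F\to W^{1,4}(\U,\C^n)$ is a smooth Fredholm map of index $n$. At a constant map $p$ its differential is onto, and the kernel consists of the constants in $T_pL$.
\item[(G2)] Let $u_j\in\mathcal F$ take values in $B(0,2R)$ and have Dirichlet integrals at most $a$, and let $\bar\partial u_j$ converge. Then either a subsequence of $u_j$ converges in $\mathcal F$, or $L$ bounds a non-constant holomorphic disc of Euclidean area at most $a$.
\end{itemize}

Fix a point $N$ of the unit sphere $S^n\subset\R^{n+1}$. The next estimate does not involve the curvature of $L$.
\medskip

\noindent{\bf Proposition 1.} {\it Let $0<\delta\le r<R/8$. Suppose that every non-constant holomorphic disc bounded by $L$ has area at least $\delta^2$. Let $g:L\to S^n$ be a smooth map such that
\begin{itemize}
\item[(i)] $N$ is a regular value with exactly one preimage;
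\item[(ii)] $g=-N$ outside a compact set $E\subset L\cap B(0,r)$;
\item[(iii)] $|g(z)-g(z')|\le1/2$ whenever $|z-z'|\le\delta$.
\end{itemize}
If $w\le0$ is psh on $B(0,3R)$ and $w\le-1$ on $E$, then
\begin{equation}\label{est}
w\le-c_0\,\frac{\log\big(R/(8r)\big)}{\log\big(R/(c_1\delta)\big)}\qquad\text{on }B(0,r).
\end{equation}
Here $c_0>0$ is absolute and $c_1\in(0,1)$ depends only on $n$ and $\Lambda$.}
\medskip

\noindent{\it Proof.} Put $s=c_1\delta$, with $c_1$ small, and let $\mathcal O=\{u\in\mathcal F:\max|\bar\partial u|<s\}$. Constants $C$ depend only on $n$ and $\Lambda$.

\step1 Let $u\in\mathcal O$. The Cauchy transform of $\bar\partial u$ is bounded by $2s$, so the maximum principle gives $|u|\le R+4s<2R$. The form $\Omega$ is exact, $L$ is Lagrangian and $u|_\T$ is contractible in $L$. Hence $\int_\U u^*\Omega=0$. Since $u_y=iu_x-2i\bar\partial u$, we have
$$
\Omega(u_x,u_y)\ge|u_x|^2/\Lambda-2\Lambda|u_x||\bar\partial u|.
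$$
Integrating, and using the Poincar\'e inequality for traces, we obtain
\begin{equation}\label{energy}
\iint|u(\tau)-u(\tau')|^2d\nu\, d\nu\le C\int_\U|\nabla u|^2\le C\int_\U|\bar\partial u|^2\le Cs^2 .
\end{equation}
For small $c_1$, this excludes the second alternative of (G2) in $\mathcal O$.

As in the degree theory of [BN95], consider the average $b(u)=\int g\circ u\,d\nu$. By (iii), (\ref{energy}) and Chebyshev's inequality,
$$
2(1-|b(u)|^2)=\iint|g(u(\tau))-g(u(\tau'))|^2d\nu\, d\nu\le\tfrac14+Cc_1^2\le1 .
$$
Thus $b$ does not vanish on $\mathcal O$.

\step2 Fix $z\in B(0,r)$. Put $\zeta_0=s/(8r)$ and $\kappa=\zeta_0/(1-\zeta_0^2)$. For $0\le\lambda\le1$ consider the system
\begin{equation}\label{sys}
\bar\partial u-\lambda\kappa\big(z-u(\zeta_0)\big)=0,\qquad \frac{b(u)}{|b(u)|}=N,\qquad u\in\mathcal O .
\end{equation}
The left sides define a smooth homotopy of Fredholm maps $\mathcal O\to W^{1,4}\times S^n$ of index $0$.

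Let $u$ be a solution. Then $\bar\partial u$ is a constant $a$, so $u$ is harmonic. Since $\langle b(u),N\rangle>0$, condition (ii) shows that
$$
\gamma=\{\tau\in\T:u(\tau)\in E\}\quad\text{has}\quad\nu(\gamma)>1/2 .
$$
By (\ref{energy}), $|u(0)|\le r+Cs$ and $|u(\zeta_0)-u(0)|\le Cs$. So $|u(\zeta_0)|\le2r$ for small $c_1$, and $|a|\le3\kappa r\le s/2$. By (G2), the solutions form a compact subset of $[0,1]\times\mathcal O$.

For $\lambda=0$ the solutions are constant, by (\ref{energy}). By (i) and (G1) there is exactly one, and it is non-degenerate. Fredholm maps are locally proper, so Smale's degree modulo $2$ [Sm65] applies near this compact set. Hence (\ref{sys}) has a solution $u$ for $\lambda=1$.

\step3 Write $u=a\bar\zeta+f(\zeta)$ with $f$ holomorphic, and put
$$
\Phi(\zeta)=a/\zeta+f(\zeta),\qquad s/R\le|\zeta|\le1 .
$$
This annulus lies in $B(0,3R)$. Moreover $\Phi=u$ on $\T$, and $\Phi(\zeta_0)=a/\kappa+u(\zeta_0)=z$.

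The subharmonic function $w\circ\Phi$ is non-positive, and it is at most $-1$ on $\gamma$. The two-constants theorem in $\{1/4<|\zeta|<1\}$ gives $w\circ\Phi\le-c_0$ on $|\zeta|=1/2$. Comparing with a linear function of $\log|\zeta|$ on $\{s/R\le|\zeta|\le1/2\}$ and evaluating at $\zeta_0$, we get (\ref{est}). \hfill$\square$

\section{Proof of Theorem 1}

\noindent{\bf 1. The continuous case.} Let $h$ be a tame chart at $z^0=0$ with $h(\R^n\cap\bar B)\subset M$. The sets $h_k(\partial B)$ stay away from $0$ for large $k$, while $h_k(0)\to0$. So for every small $R$ we have $B(0,3R)\subset h_k(B)$ when $k$ is large.

Choose a smooth Jordan curve $\Gamma\subset\C$ that contains a real interval around $0$ and is so small that $h(\Gamma^n)\subset B(0,R/2)$. The torus $L_k=h_k(\Gamma^n)$ is Lagrangian for $\Omega_k=(h_k)_*\omega_0$. Let $a_\Gamma$ be the area enclosed by $\Gamma$. The $\Omega_k$-area of a non-constant holomorphic disc bounded by $L_k$ is a positive integer multiple of $a_\Gamma$. Its Euclidean area is therefore at least $a_\Gamma/\Lambda$.

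Fix a smooth map $g_0:\R^n\to S^n$ that equals $-N$ outside the unit ball and has $N$ as a regular value with one preimage. For small $\rho$ define $g$ on $L_k$ by $g(h_k(x))=g_0(x/\rho)$ for real $x$ with $|x|\le\rho$, and by $g=-N$ elsewhere. Put $E_\rho=h(\R^n\cap\bar B(0,\rho))$ and choose $r<R/8$ with $E_\rho\subset B(0,r)$.

The inverse of $h|_{\Gamma^n}$ is uniformly continuous. So there is $\delta>0$, independent of $k$, for which the hypotheses of Proposition 1 hold when $k$ is large. The set $\{w<-1\}$ is open for psh $w$, and $h_k\to h$. Therefore
\begin{equation}\label{star}
\text{(\ref{est}) holds for every psh $w\le0$ on $B(0,3R)$ with $w<-1$ on $E_\rho$.}
\end{equation}
If a negative psh function $v$ on $B(0,3R)$ equals $-\infty$ on $E_\rho$, apply this to $tv$ and let $t\to0^+$. We get $v\equiv-\infty$ on $B(0,r)$. So $E_\rho$ is non-pluripolar for all small $\rho$, which proves (a).
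\medskip

\noindent{\bf 2. The H\"older case.} Suppose that
$$
c|x-x'|^{1/\alpha}\le|h(x)-h(x')|\le C|x-x'|^\alpha
$$
for real $x,x'$. For fixed $R$ and $\Gamma$ and small $\rho$, we can take $r=2C\rho^\alpha$ and $\delta=c'\rho^{1/\alpha}$. The quotient of logarithms in (\ref{est}) then tends to $\alpha^2$ as $\rho\to0$.

Assume that $u$ is psh, $u(0)=0$, and $u<-1$ on $M\setminus(P\cup\{0\})$ near $0$. Put $\eps=c_0\alpha^2/4$. Choose $R$ so small that this holds on $B(0,3R)$ and that $u\le\eps$ there. Let $v\not\equiv-\infty$ be negative and psh on this ball, with $v=-\infty$ on $P\cup\{0\}$. For small $\rho$, (\ref{star}) gives
$$
u-\eps+tv\le-2\eps\quad\text{on }B(0,r),\qquad\text{for all }t>0 .
$$
Hence $u\le-\eps$ almost everywhere on $B(0,r)$, and the submean inequality gives $u(0)\le-\eps$. This contradiction proves (b). \hfill$\square$
\medskip

\noindent{\bf 3. Examples.} Let $\varphi$ be continuous near $0\in\R^n$, with $\|D\varphi-D\varphi^T\|\le\kappa<2$ in operator norm. Let $\varphi_k$ be its mollifications and put $h_k(x+iy)=x+i(y+\varphi_k(x))$. Then $\Omega_k=\omega_0-\sum dx_j\wedge d\varphi_{k,j}$ is uniformly bounded. For $\xi=a+ib$,
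$$
\Omega_k(\xi,i\xi)=|\xi|^2+\langle a,(D\varphi_k-D\varphi_k^T)b\rangle\ge(1-\kappa/2)|\xi|^2 .
$$
So the graph of $\varphi$ is $C^0$-generic, and it is H\"older generic if $\varphi$ is H\"older. A generic $C^1$ manifold contains such a graph through each point, in suitable affine coordinates. For $\varphi(x)=(-x_2,x_1)$ we have $\kappa=2$, and the graph is a complex line.

Part (b) can fail for a $C^0$-generic set, even for a gradient graph. Let $\gamma(s)=(s,e^{-1/s})$. By [W00], the arc $i\gamma(s)$, $s>0$, is plurithin at $0\in\C^2$. So there is a psh function $u$ with $u(0)=0$ and $u<-1$ on the balls $B(i\gamma(s),\eta(s))$, $0<s\le s_0$, for some smooth $\eta$ with $0<\eta(s)\le s$. Let $s(r)$ be the inverse of
$$
r(s)=\frac{\eta(s_0)}3\exp\Big(-\int_s^{s_0}\frac{5+|\eta'|}{\eta}\Big).
$$
Then $r+2rs'(r)<\eta(s(r))$. The function $F(x)=\langle x,\gamma(s(|x|))\rangle$ therefore satisfies $|x+i\nabla F(x)-i\gamma(s)|<\eta(s)$, where $s=s(|x|)$. Thus $F$ is of class $C^1$, $\nabla F(0)=0$, and the graph of $\nabla F$ is plurithin at $0$.

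\section{Proof of Theorem 2}

We recall the definition of $c_{EH}$ from [EH89] and [Si90]; see also [JL19]. Let $\mathcal H$ consist of the smooth functions $H\ge0$ on $\C^n$ that vanish on some non-empty open set and equal $a|z|^2+b$ near infinity, with $a>\pi$ and $a\notin\pi\Z$. For a loop $x=\sum x_k\tau^k\in H^{1/2}(\T,\C^n)$ put
$$
\mathcal A_H(x)=\pi\sum k|x_k|^2-\int H\circ x\,d\nu .
$$
A minimax assigns to each $H\in\mathcal H$ a positive critical value $c(H)$ of $\mathcal A_H$. It satisfies $|c(H)-c(H')|\le\sup|H-H'|$. For each unit vector $e$, the linking property gives
\begin{equation}\label{link}
c(H)\le\sup\Big\{\mathcal A_H(x):\ x=se\tau+\sum_{k\le0}x_k\tau^k,\ s>0\Big\}.
\end{equation}
By continuity, finite sums suffice here. Finally, $c_{EH}(K)$ is the infimum of $c(H)$ over all $H\in\mathcal H$ that vanish near $K$.

\step1 Let $K'$ be a non-pluripolar compact set, $V=V_{K'}^*$ and $\rho=\lc K'$. We claim that there is a unit vector $e$ such that
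\begin{equation}\label{pole}
\int V\big(se\bar\tau+f(\tau)\big)\,d\nu\ge\log(s/\rho)
\end{equation}
for all $s>0$ and all polynomial maps $f:\C\to\C^n$.

The function $W(\lambda,z)=V(z/\lambda)+\log|\lambda|$ is psh for $\lambda\ne0$ and locally bounded above on $\C^{n+1}$. So it extends as a psh function, and $W(t\lambda,tz)=W(\lambda,z)+\log|t|$. Choose $z_j\to\infty$ with $V(z_j)-\log|z_j|\to-\log\rho$ and $z_j/|z_j|\to e$. Upper semicontinuity gives $W(0,e)\ge-\log\rho$. Now (\ref{pole}) is the submean inequality for $\zeta\mapsto W(\zeta,se+\zeta f(\zeta))$.

\step2 Let $K'$ be the closed $\eps$-neighbourhood of $K$. Then $V=0$ near $K$ and $e^{2V}\le C(1+|z|^2)$. So some $H\in\mathcal H$ vanishes near $K$ and satisfies $H\ge\pi\rho^2(e^{2V}-1)$. For a loop $x$ as in (\ref{link}), inequality (\ref{pole}) and Jensen's inequality give $\int e^{2V\circ x}d\nu\ge s^2/\rho^2$. Hence
$$
\mathcal A_H(x)\le\pi s^2-\pi\rho^2(s^2/\rho^2-1)=\pi\rho^2 .
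$$
The logarithmic capacity is continuous along decreasing sequences of compact sets [Ko88]. Letting $\eps\to0$, we get $c_{EH}(K)\le\pi(\lc K)^2$.

\step3 We pass to $c_{HZ}$ by a standard continuity argument. By definition, $c_{HZ}(D)$ is the supremum of $m=\max G$ over the smooth $G\ge0$ that vanish on an open set, equal $m$ outside a compact set $K\subset D$, and have no non-constant periodic orbit of period at most $1$.

Take such a $G$, and let $H\in\mathcal H$ vanish near $K$. For $0\le t\le1$, the $1$-periodic orbits of $H+tG$ that meet $K$ are constant and have non-positive action. The others are orbits of $H$. Thus $c(H+tG)+tm$ is a critical value of $\mathcal A_H$.

These critical values form a nowhere dense set [HZ94, \S5.2]. (The $1$-periodic orbits of $H$ lie in a compact set, so the compactly supported case applies.) By continuity, $c(H+tG)+tm$ is constant in $t$, and $c(H)=c(H+G)+m>m$. So $m\le c_{EH}(K)\le\pi(\lc D)^2$.

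\step4 A balanced pseudoconvex domain is $D=\{p<1\}$, where the Minkowski function $p$ has psh logarithm and $\max_{|z|=1}p=1/r$. For compact $K\subset D$ we have $V_K^*\ge\log p$, so $\lc D\le r$. Since $B(0,r)\subset D$, the stated equalities follow. The corollary follows in the same way from $V_K^*\ge d^{-1}\log|Q|$. \hfill$\square$

\section{Moser's construction}

We regard $\C^n$ as $\PP^n\setminus\Pi_\infty$, where $\Pi_\infty=\{Z_0=0\}$, and put $\FS=dd^c\log(1+|z|^2)$. We write $m_{FS}$ for $m_{\FS}$, and now $B=B(0,1)$. The map
$$
j(z)=z/\sqrt{\pi(1+|z|^2)}
$$
is a symplectomorphism from $(\C^n,\FS)$ onto $(B(0,\pi^{-1/2}),\omega_0)$. If $m_{FS}(K)>A$, regularization on $\PP^n$ gives a \emph{smooth} $\FS$-psh function $\varphi$ with
\begin{equation}\label{phi}
\max\varphi=0,\qquad\varphi<-A\ \text{ on }K .
\end{equation}

Let $\mathcal T$ be the convex set of smooth real $1$-forms $\beta$ on $\PP^n$ such that $\Omega_\beta=\FS+d\beta$ has positive definite $(1,1)$-part. These forms are symplectic, and so are their restrictions to a complex hyperplane $\Pi$. For a segment $\beta_t=(1-t)\beta_0+t\beta_1$ in $\mathcal T$, define $Y_t$ by
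$$
\iota_{Y_t}\Omega_{\beta_t}=\beta_0-\beta_1+dF_t .
$$
For any functions $F_t$, the time-one map of $Y_t$ pulls $\Omega_{\beta_1}$ back to $\Omega_{\beta_0}$.

We choose $F_t$ to vanish on $\Pi$, with $dF_t=\beta_1-\beta_0$ on the $\Omega_{\beta_t}$-orthogonal complement of $T\Pi$. To do so, take the fibrewise linear function with this differential on a thin tubular neighbourhood of $\Pi$, and cut it off. Then $Y_t$ is tangent to $\Pi$. If the tube is thin enough, $Y_t$ vanishes on any given compact set disjoint from $\supp(\beta_1-\beta_0)$.

We call the time-one map the \emph{transport}, and compose transports along polygonal paths. Transport around a closed polygon based at $0$ is a symplectomorphism of $(\PP^n,\FS)$ that preserves $\Pi$. Multiplying the vertices by $\lambda\in[0,1]$ joins it smoothly to the identity through maps of the same kind.
\medskip

\noindent{\bf Proposition 2.} {\it Let $f\in C_c^\infty(B)$ satisfy $|f|\le1$ and $\omega'=\FS+dd^cf\ge\FS/4$. Let $k$ be the transport along a polygonal path from $0$ to $d^cf$ whose vertices are supported in $B$, so that $k^*\omega'=\FS$. If $K\subset B$ is compact and $m_{FS}(K)>A>0$, then a compactly supported Hamiltonian diffeomorphism of $(\C^n,\FS)$ maps $k^{-1}(K)$ into $j^{-1}(\{|z_1|^2<C_n/A\})$.}
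\medskip

\noindent{\it Proof.} We may assume that $A$ is large. We shall concentrate almost all the volume in a small ball without changing the form near $K$. Producing symplectic balls by such a deformation goes back to [MP94]. The form (\ref{beta}) below is what allows us to keep $K$ fixed. Constants depend only on $n$.

\step1 Take $\varphi$ as in (\ref{phi}). Fix a connected open neighbourhood $\mathcal N$ of the identity in $U(n+1)$ such that $W\Pi_\infty\cap\bar B=\emptyset$ for $W\in\mathcal N$. The points $p=W[0:1:0:\dots:0]$ fill an open set. Normalized $\FS$-psh functions are bounded in $L^1$, so we can choose $W\in\mathcal N$ with $\varphi(p)\ge-C$. Put
$$
\Pi=W\Pi_\infty\ni p,\qquad\mu=|(W^{-1}Z)_1|^2/|Z|^2 .
$$
In unitary affine coordinates $w$ centred at $p$ we have $\mu=1/(1+|w|^2)$.

\step2 Given $\eps\in(0,1)$, we construct a smooth function $\theta$ with the following properties:
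\begin{itemize}
\item[(i)] $0\le\theta\le1-\eps$, and $\theta=0$ near $K$;
\item[(ii)] near $p$, $\theta$ is a constant $\theta_0\ge1-\eps-C/A$;
\item[(iii)] $dd^c\theta\ge-(C/A)\FS$ everywhere, and $dd^c\theta\ge0$ on $\{|w|<1\}$.
\end{itemize}
Let $\eta$ be a fixed smooth function of $\mu$, with values in $[0,1]$, that equals $-\log\mu$ for $\mu\ge1/2$. For $0\le\sigma\le1$ put
$$
u_\sigma=\varphi+\eta+\sigma\big(\eta+\log(1-\mu)\big).
$$
Then $u_\sigma\le\varphi+2$ and $dd^cu_\sigma\ge-C\FS$. On $\{|w|<1\}$ the function $u_\sigma=u_0+\sigma\log|w|^2$ is psh.

Choose a small closed ball about $p$ on which $u_0>u_0(p)-1$. It misses $K$, since $A$ is large. Choose $\sigma>0$ so that $u_\sigma>u_0(p)-2$ on its boundary. Inside this ball, replace $u_\sigma$ by a regularized maximum of $u_\sigma$ and $u_0(p)-3$. The resulting function $u$ is smooth and equals $u_0(p)-3\ge-C$ near $p$. Also $u\le2$ everywhere, and $u<2-A$ on $K$.

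Let $\chi$ be smooth and convex, with $\chi(t)=\max(t,0)$ for $|t|\ge1/2$. Then $\theta=(1-\eps)A^{-1}\chi(u+A-3)$ has the required properties.

\step3 For $0<\tau\le1$ put $g_\tau=\log(1-\mu+\tau\mu)$. The form $\omega_\tau=\FS+dd^cg_\tau=dd^c\log(\tau+|w|^2)$ is K\"ahler. Set $G=g_\tau-f-1\le0$ and
\begin{equation}\label{beta}
\beta'=d^cf+\theta\,d^cG-G\,d^c\theta,\qquad\beta''=\theta_0\,d^cg_\tau .
\end{equation}
The form $d\theta\wedge d^cG-dG\wedge d^c\theta$ has no $(1,1)$-part. Hence
$$
\Omega_{\beta'}^{1,1}=(1-\theta)\,\omega'+\theta\,\omega_\tau+|G|\,dd^c\theta .
$$
The first term is at least $\eps\FS/4$. The last can fail to be non-negative only where $\mu\le1/2$, and there $|G|\le3$. So for $\eps=C_1/A$ with $C_1$ large, $\beta'\in\mathcal T$ for every $\tau$. Clearly $\beta''\in\mathcal T$. Moreover $\beta'=\beta''$ near a closed ball $\Delta=\{|w|\le r_0\}$ that is independent of $\tau$ and disjoint from $K$.

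\step4 Let $\Psi$ be the transport around the polygon
$$
0\to\dots\to d^cf\to\beta'\to\beta''\to0 .
$$
Its first part is $k$. The next segment fixes $K$, and the following one fixes $\Delta$. At that stage the image of $k^{-1}(K)$ is therefore disjoint from $\Delta$.

On the last segment everything is invariant under rotations of $w$. There $F_t=0$ and the flow is radial. It maps $\Delta$ onto a ball $\{|w|\le r_1\}$. Comparing the areas of central discs gives
$$
\frac{r_1^2}{1+r_1^2}=(1-\theta_0)\frac{r_0^2}{1+r_0^2}+\theta_0\frac{r_0^2}{\tau+r_0^2}\ge\theta_0-\eps
$$
for small $\tau$. Thus $\Psi(k^{-1}(K))\subset\{\mu<C/A\}$.

Let $W_\lambda$ join the identity to $W$ in $\mathcal N$. Let $\Psi_\lambda$ join the identity to $\Psi$ through symplectomorphisms that preserve $\Pi$. Move $k^{-1}(K)\subset B$ first by $W_\lambda^{-1}$, and then by $W^{-1}\Psi_\lambda$. This isotopy is Hamiltonian because $\PP^n$ is simply connected. The moving set never meets $\Pi_\infty$, and it ends in $\{|Z_1|^2<(C/A)|Z|^2\}$. Cutting off the Hamiltonian near $\Pi_\infty$ completes the proof. \hfill$\square$

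\section{Proof of Theorems 3 and 4}

\noindent{\bf 1. The Euclidean case.} Let $\phi=|z|^2+O(|z|^3)$ be smooth near $0$. Let $\chi\in C_c^\infty(B(0,3))$ equal $1$ on $B(0,2)$, and put
\begin{equation}\label{model}
f_0=\chi(z/\rho_0)\big(\phi-\log(1+|z|^2)\big),\qquad\omega_1=\FS+dd^cf_0 .
\end{equation}
For small $\rho_0$ we have $f_0\in C_c^\infty(B)$, $|f_0|\le1/2$ and $\omega_1\ge\FS/2$. Also $\omega_1=dd^c\phi$ on $B(0,2\rho_0)$. Let $k_0$ be the transport from $0$ to $d^cf_0$.

For Theorem 3 take $\phi=|z|^2$. The functions $2u-\log(1+|z|^2)$, with $u$ as in the definition of $V_{\rho_0K}^*$, show that $m_{FS}(\rho_0K)\ge-2\log\lc(\rho_0K)>A$. Let $\psi$ be given by Proposition 2 for $\rho_0K$. Then
$$
z\mapsto\frac{\sqrt\pi}{\rho_0}\;j\circ\psi\circ k_0^{-1}(\rho_0z)
$$
is a symplectic embedding of $(B(0,2),\omega_0)$ that sends $K$ into $\{|z_1|^2<C_n/A\}$. On a smaller concentric ball, such an embedding agrees with a compactly supported Hamiltonian diffeomorphism of $\C^n$ (extension after restriction, [EH89]). This proves Theorem 3. \hfill$\square$
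\medskip

\noindent{\bf 2. The K\"ahler case.} Call two Hamiltonians on $[0,1]\times X$ equivalent if their flows are homotopic with fixed end points and their integrals against $dt\wedge\omega^n$ agree. The classes $[H]$ form a group $\mathcal G$ under $(H\#G)_t=H_t+G_t\circ(\phi_H^t)^{-1}$, where $\phi_H^t$ is the flow of $H$. Put
$$
\|a\|=\inf_{[H]=a}\int_0^1\max_X|H_t|\,dt,\qquad d(a,b)=\|a^{-1}b\| .
$$
This pseudometric is bi-invariant. The formula for $\#$ gives
\begin{equation}\label{hofer}
d([H],[G])\le\max|H-G|,\qquad d([f][g],[f+g])\le\max|\{f,g\}|,
\end{equation}
where $f$ and $g$ are independent of time.

Let $\mathcal G_K$ be the subgroup of classes of Hamiltonians supported in $X\setminus K$. Let $\mathcal G_0$ consist of those $a$ for which $d(a,\mathcal G_K)\to0$ uniformly as $m_\omega(K)\to\infty$. By bi-invariance, $\mathcal G_0$ is a closed subgroup. We shall prove that $\mathcal G_0=\mathcal G$.

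\step1 After multiplying $\omega$ by a constant, we may assume that every $x\in X$ is the centre of a symplectically embedded ball $e:B(0,2)\to X$. Choose holomorphic coordinates at $x$ with $\omega=dd^c\phi$ and $\phi=|z|^2+O(|z|^3)$. Form the model (\ref{model}).

Every symplectic germ between two points of a ball extends to a compactly supported Hamiltonian diffeomorphism of the ball. So we can adjust $e$ to have $e\circ j\circ k_0^{-1}=\mathrm{id}$ near $x$. Fix concentric coordinate balls $U_1\Subset U_2\Subset U_3\Subset B$ on which this holds and $\omega_1=\omega$.

Fix $f\in C_c^\infty(U_1)$. In steps $2^0$--$4^0$ we show that $[f]\in\mathcal G_0$. Let $N$ be a large integer. Constants will not depend on $N$ or $K$.

Put $K_0=K\cap\bar U_2$, which we may assume non-empty. If $m_\omega(K)>A$, the Chern--Levine--Nirenberg inequality bounds the Bedford--Taylor capacity: $\mathrm{Cap}(K_0,U_3)\le C/A$ (see [GZ05]). By [AT84], $\sup_{U_3}V_{K_0}^*\ge c\,\mathrm{Cap}(K_0,U_3)^{-1/n}$. Hence $m_{FS}(K_0)\to\infty$ uniformly as $m_\omega(K)\to\infty$.

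So when $m_\omega(K)$ is large enough, there is $\varphi$ as in (\ref{phi}) with $\varphi<-e^{2N+1}$ on $K_0$. On $B$ put
$$
u=\varphi+\log(1+|z|^2)-2\le-1,\qquad\ell=\log(-u).
$$
Since $u$ is psh, $-dd^c\ell\ge d\ell\wedge d^c\ell$. Also $\ell>2N+1$ on $K_0$.

\step2 We stretch the metric across the level sets of $\ell$, in the manner of a Poincar\'e metric. Let $q$ be smooth, concave and non-decreasing, with $q(t)=t$ for $t\le2N$ and $q$ constant for $t\ge2N+1$. Let $\rho\in C_c^\infty(U_3)$ equal $1$ near $\bar U_2$, with $0\le\rho\le1$. Put
$$
P=-N^{-3/2}\rho^2q(\ell).
$$
Apply the Cauchy--Schwarz inequality to the cross terms in $dd^cP$. For large $N$ and $0\le t\le1$ this gives
\begin{equation}\label{stretch}
\omega^t:=\omega_1+t\,dd^cP\ge\tfrac12\omega_1+\tfrac12tN^{-3/2}\rho^2q'(\ell)\,d\ell\wedge d^c\ell .
\end{equation}
Write $\omega'=\omega_1+dd^cP$. Let $\Phi$ be the transport from $d^cf_0$ to $d^c(f_0+P)$, so that $\Phi^*\omega'=\omega_1$. It is supported in $U_3$. It is the identity near $K_0$, where $P$ is constant. By (\ref{stretch}), its generating field satisfies
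$$
|Y_t|_{\omega_1}\le C|dP|_{\omega^t}\le C\big(t^{-1/2}N^{-3/4}+N^{-1/2}\big).
$$
So $\Phi$ moves points by at most $CN^{-1/2}$.

\step3 Let $v=\chi_1(\ell/N)$, where $\chi_1:\R\to[0,1]$ is smooth, equals $0$ on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. By (\ref{stretch}), $|dv|_{\omega'}\le CN^{-1/4}$ and $|df|_{\omega'}\le C$ on $U_1$. Put
$$
f_1=(vf)\circ\Phi,\qquad f_2=((1-v)f)\circ\Phi .
$$
Both functions are supported in $U_2$, and $f_2$ vanishes near $K_0$. Hence $[f_2]\in\mathcal G_K$. Moreover
$$
|f_1+f_2-f|\le CN^{-1/2},\qquad|\{f_1,f_2\}_\omega|=|f\{v,f\}_{\omega'}|\circ\Phi\le CN^{-1/4}.
$$
By (\ref{hofer}),
\begin{equation}\label{split}
d([f],\mathcal G_K)\le\|[f_1]\|+CN^{-1/4}.
\end{equation}

\step4 On $K_1=\supp(vf)$ we have $\ell\ge N$, hence $\varphi\le2-e^N$. So $m_{FS}(K_1)\ge e^N-2$. Apply Proposition 2 to $K_1$, the potential $f_0+P$ and the transport $k=\Phi\circ k_0$. Note that $k^{-1}(K_1)=k_0^{-1}(\supp f_1)$.

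Carry the resulting Hamiltonian isotopy to $X$ by $e\circ j$. It conjugates $[f_1]$ to $[f_3]$, where $|f_3|\le\max|f|$ and
$$
\supp f_3\subset e(\{|z|<1,\ |z_1|<\eta\}),\qquad\eta=C\exp(-N/2).
$$

We now use Sikorav's trick [Si90]. For $0\le l<N$, cutting off a linear Hamiltonian gives $T_l\in\mathcal G$ that translates $e(B)$ by $3l\eta$ in the $z_1$-direction, with $\|T_l\|\le CN\eta$. Put $a=[f_3/N]$, so that $[f_3]=a^N$. The conjugates $T_laT_l^{-1}$ are generated by functions with disjoint supports. Their product therefore has norm at most $\max|f|/N$. Since $d(a,T_laT_l^{-1})\le2\|T_l\|$, we get
$$
\|[f_1]\|=\|a^N\|\le\max|f|/N+CN^2\eta .
$$
Together with (\ref{split}), this proves that $[f]\in\mathcal G_0$.

\step5 By (\ref{hofer}), $([f/m][g/m])^m\to[f+g]$ as $m\to\infty$. So the functions $f$ with $[tf]\in\mathcal G_0$ for all real $t$ form a vector space. By a partition of unity, this space is $C^\infty(X)$. Every $[H]$ is a limit of products of time-independent classes, obtained by freezing $H$ on short time intervals. Hence $\mathcal G_0=\mathcal G$.

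Let $H$ generate $\psi$. For large $m_\omega(K)$ we can write $[H]=[E][G]$, with $G$ supported in $X\setminus K$ and $\|[E]\|<\delta/2$. The time-one map of $E$ has Hofer norm less than $\delta$ and equals $\psi$ near $K$. This proves (a).

\step6 Apply the equality $\mathcal G_0=\mathcal G$ to the constant Hamiltonian $1$. For $m_\omega(K)>A_0$ we get $[1]=[G][E]$, with $G$ supported in $X\setminus K$ and $\int_0^1\max|E_t|\,dt<1/2$. After reparametrizing time, $G$ and $E$ vanish near $t=0,1$, and $|E|<1$.

Let $m(t)$ be the mean of $(G\#E)_t$ over $X$, so that $\int_0^1m\,dt=1$. Choose $b\in C_c^\infty(X\setminus K)$ with mean $1$. The class of $(1-m(t))b$ is trivial. Hence
$$
F=\big((1-m(t))b\big)\#G\#E-1
$$
generates a contractible loop of Hamiltonian diffeomorphisms. It is periodic in time, has mean zero at each time, and is negative on $K$. By [EP09, Theorem 2.1], a closed set on which such a Hamiltonian never vanishes is stably displaceable. This proves (b). \hfill$\square$
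\bigskip

\noindent{\bf Open problems:} Theorem 1 removes pluripolar sets, whereas [SZ13] removes all null sets from a $C^2$ manifold. Does a H\"older generic set remain non-plurithin after a set of $n$-dimensional Hausdorff measure zero is removed? Also, can the cylinder in Theorem 3 have any radius larger than $C_n\lc K$?

\begin{center}\textbf{References}\end{center}

\noindent[Al96] H. Alexander: {\it Gromov's method and Bennequin's problem}. Invent. Math. 125 (1996), 135--148.

\noindent[AT84] H. Alexander and B. A. Taylor: {\it Comparison of two capacities in $\C^n$}. Math. Z. 186 (1984), 407--417.

\noindent[BN95] H. Brezis and L. Nirenberg: {\it Degree theory and BMO, I}. Selecta Math. 1 (1995), 197--263.

\noindent[C92] B. Coupet: {\it Construction de disques analytiques et r\'egularit\'e de fonctions holomorphes au bord}. Math. Z. 209 (1992), 179--204.

\noindent[DS95] J. Duval and N. Sibony: {\it Polynomial convexity, rational convexity, and currents}. Duke Math. J. 79 (1995), 487--513.

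\noindent[EW10] A. Edigarian and J. Wiegerinck: {\it Shcherbina's theorem for finely holomorphic functions}. Math. Z. 266 (2010), 393--398.

\noindent[EH89] I. Ekeland and H. Hofer: {\it Symplectic topology and Hamiltonian dynamics}. Math. Z. 200 (1989), 355--378.

\noindent[EP09] M. Entov and L. Polterovich: {\it Rigid subsets of symplectic manifolds}. Compos. Math. 145 (2009), 773--826.

\noindent[Gr85] M. Gromov: {\it Pseudo holomorphic curves in symplectic manifolds}. Invent. Math. 82 (1985), 307--347.

\noindent[GZ05] V. Guedj and A. Zeriahi: {\it Intrinsic capacities on compact K\"ahler manifolds}. J. Geom. Anal. 15 (2005), 607--639.

\noindent[GHR22] J. Gutt, M. Hutchings and V. G. B. Ramos: {\it Examples around the strong Viterbo conjecture}. J. Fixed Point Theory Appl. 24 (2022); arXiv:2003.10854.

\noindent[HZ94] H. Hofer and E. Zehnder: {\it Symplectic invariants and Hamiltonian dynamics}. Birkh\"auser, 1994.

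\noindent[HLS15] V. Humili\`ere, R. Leclercq and S. Seyfaddini: {\it Coisotropic rigidity and $C^0$-symplectic geometry}. Duke Math. J. 164 (2015), 767--799.

\noindent[JL19] R. Jin and G. Lu: {\it Generalizations of Ekeland--Hofer and Hofer--Zehnder symplectic capacities and applications}. arXiv:1903.01116.

\noindent[Ko88] S. Ko\l odziej: {\it The logarithmic capacity in $\C^n$}. Ann. Polon. Math. 48 (1988), 253--267.

\noindent[MP94] D. McDuff and L. Polterovich: {\it Symplectic packings and algebraic geometry}. Invent. Math. 115 (1994), 405--429.

\noindent[MS12] D. McDuff and D. Salamon: {\it $J$-holomorphic curves and symplectic topology}. Second edition, Amer. Math. Soc., 2012.

\noindent[Mc20] M. McLean: {\it Birational Calabi--Yau manifolds have the same small quantum products}. Ann. of Math. 191 (2020), 439--579.

\noindent[MRV26] A. Melo, V. G. B. Ramos and A. Vicente: {\it Symplectic capacities of $S^1$-invariant dynamically convex domains in $\R^4$}. arXiv:2606.02452.

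\noindent[Sa76] A. Sadullaev: {\it A boundary uniqueness theorem in $\C^n$}. Mat. Sb. 101 (1976), 568--583.

\noindent[SZ13] A. Sadullaev and A. Zeriahi: {\it Subsets of full measure in a generic submanifold in $\C^n$ are non-plurithin}. Math. Z. 274 (2013), 1155--1163.

\noindent[SZ16] A. Sadullaev and A. Zeriahi: {\it H\"older regularity of generic manifold}. arXiv:1602.01964.

\noindent[Si90] J.-C. Sikorav: {\it Syst\`emes hamiltoniens et topologie symplectique}. ETS Editrice, Pisa, 1990.

\noindent[Sm65] S. Smale: {\it An infinite dimensional version of Sard's theorem}. Amer. J. Math. 87 (1965), 861--866.

\noindent[Us15] M. Usher: {\it Observations on the Hofer distance between closed subsets}. Math. Res. Lett. 22 (2015); arXiv:1409.2577.

\noindent[W00] J. Wiegerinck: {\it The pluripolar hull of $\{w=e^{-1/z}\}$}. Ark. Mat. 38 (2000), 201--208.

\end{document}
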